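\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bk}{\Bbbk}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\imunit}{\mathsf i}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}

\title{Algebraically independent dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, over every field, the dynamical degrees of rational selfmaps of the projective plane generate a field of infinite transcendence degree. They include an integer multiple of $e^{2\pi\sqrt N}$ for every large integer $N$.
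\end{abstract}
\maketitle

\section*{Introduction}

Let $f$ be a dominant rational selfmap of a smooth projective surface, and let $H$ be an ample divisor. The \emph{dynamical degree}
\[
\lambda(f)=\lim_{n\to\infty}(f^{n*}H\cdot H)^{1/n}
\]
measures how fast the iterates of $f$ grow in complexity. It is independent of $H$ and is unaffected by birational conjugation or by extension of the ground field.

Only countably many real numbers arise in this way~\cite{BF00,Ure18}, and those coming from birational surface maps are algebraic integers~\cite{DF01}. Bell, Diller and Jonsson~\cite{BDJ20} discovered that, in characteristic different from two, a rational selfmap of $\bP^2$ can have a transcendental dynamical degree. They also raised the problem of saying more about the set of possible values.

A basic measure of the size of this set is the transcendence degree of the field it generates. By~\cite{BDJ20} this is at least one. We show that it is infinite, and we remove the restriction on the characteristic.

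\begin{mainthm}
For every sufficiently large integer $N$ there is a positive integer $K_N$ with the following property. Over any field $\bk$ there exists a dominant rational map $f_N\colon\bP^2_\bk\dashrightarrow\bP^2_\bk$ such that
\[
\lambda(f_N)=K_N\,e^{2\pi\sqrt N}.
\]
These dynamical degrees are all transcendental, and an infinite subfamily of them is algebraically independent over $\Q$.
\end{mainthm}

The conclusion on algebraic independence is optimal. It holds over all fields, the transcendence degree is the largest that countability permits, and it fails both in dimension one and for birational maps of the plane. By taking products we also obtain a single selfmap of $\bP^d$ with $\lfloor d/2\rfloor$ algebraically independent dynamical degrees; see Corollary~\ref{cor:products}.

\subsection*{Strategy of the proof}
In~\cite{BDJ20} the map comes first, and the difficulty is to prove that the root of the resulting power series is transcendental. We go in the opposite direction, starting from a number and designing a map. Put $z=e^{-2\pi\sqrt N}$. By the theory of complex multiplication,
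\begin{equation}\tag{$\star$}
1+2z^4+2z^{16}+\cdots=\kappa\,(z+z^9+z^{25}+\cdots)
\end{equation}
for an algebraic number $\kappa$. We construct a map whose degree growth is governed by this equation.

In \S1 we attach a rational map to certain piecewise linear selfmaps $T$ of $\R^2$, and we compute its dynamical degree from a positive eigenfunction. In \S2 we choose $T$ so that the relevant orbits act as clocks. They visit prescribed sectors at times given by a quadratic polynomial, so partial theta series appear in the eigenvalue equation. We can choose the coefficients of these series freely in a small range, with one exception: the series with the fastest growing terms comes with a comparatively large coefficient that is forced on us.

In \S3 we use the duplication formula for theta functions to cancel the unwanted series against the others. We then rewrite~($\star$) as a linear system of the type produced in \S2. Algebraic independence follows from work of Philippon and Diaz on the exponential function.

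\subsection*{Context}
Bell, Diller, Jonsson and Krieger~\cite{BDJK24} found birational selfmaps of $\bP^d$, $d\ge3$, with transcendental first dynamical degree, again in characteristic different from two. For $d\ge 6$, Sugimoto~\cite{Sug25} gave birational maps all of whose intermediate dynamical degrees are transcendental. The Diophantine side of~\cite{BDJ20} has been revisited by Nguyen~\cite{Ngu26}. All of this work concerns the transcendence of one number at a time. As far as we know, it was open whether two dynamical degrees can be algebraically independent, and whether transcendental ones exist in characteristic two.

The counting argument in \S1 is a variant of the ones in~\cite{BDJ20,BDJK24}. There, points on the toric boundary are moved by a monomial map and new ones are created by an involution. Here the motion is piecewise linear, as for the maps studied by Diller and Lin~\cite{DL16}. The clocks and the use of complex multiplication appear to be new.

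\subsection*{Outlook}
Our proof does not identify the algebraically independent subfamily. Schanuel's conjecture predicts that any family of squarefree $N$ will do. We have not tried to estimate $K_N$.

We also leave open two questions about birational maps of $\bP^d$, $d\ge3$. Do their dynamical degrees generate a field of infinite transcendence degree? Can $\lambda_1,\dots,\lambda_{d-1}$ be algebraically independent for a single map? Our construction clears denominators by rescaling $T$, which is not possible for invertible maps.

\section{Rational maps from piecewise linear data}

In this section we reduce the construction of rational maps to a problem in $\R^2$. Call a number $\mu>0$ \emph{realizable} if there is a positive integer $K$ such that, over every field, $K\mu$ is the dynamical degree of a dominant rational selfmap of $\bP^2$.

\subsection{Setup}
Write $e_1,e_2$ for the standard basis of $\R^2$ and $|\cdot|$ for the Euclidean norm. By a \emph{PL function} we mean a continuous \emph{even} function on $\R^2$ that agrees with a rational linear form on each of the sectors cut out by finitely many rational lines through the origin. Such a function can be written as
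\begin{equation}\label{eq:zonal}
\varphi(w)=\sum_m c_m\,|\langle m,w\rangle|,\qquad c_m\in\Q,
\end{equation}
where $m$ runs over a finite set of pairwise non-proportional primitive vectors of $\Z^2$. Indeed, choose $c_m$ so that $2c_m m$ is the jump of the gradient of $\varphi$ across $m^\perp$. The difference of the two sides is then linear and even, hence zero. The function $\varphi$ is convex if and only if all $c_m\ge0$.

\begin{proposition}\label{prop:tropical}
Let $U\subset\Q^2\setminus\{0\}$ be a finite set containing $\pm e_1$ and $\pm e_2$. Let $\psi_u$, $u\in U$, be convex PL functions, and put $T(w)=-\sum_{u\in U}\psi_u(w)\,u$. Suppose that:
\begin{itemize}
\item[(i)] if $w\ne0$, then $T(w)\notin\R u$ for all $u\in U$;
\item[(ii)] there is a union $\Omega\subset\R^2\setminus\{0\}$ of open rays such that $U\subset\Omega$, $T(\Omega)\subset\Omega$, and each $\psi_u$ is linear near every point of $\Omega$;
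\item[(iii)] there are $\mu>0$ and a function $V$ on $\Omega$, positively homogeneous of degree one, such that $V(w)/|w|$ lies between two positive constants and
\begin{equation}\label{eq:eigen}
\mu V(w)=V(Tw)+\sum_{u\in U}\psi_u(w)V(u)\qquad\text{for }w\in\Omega.
\end{equation}
\end{itemize}
Then $\mu$ is realizable.
\end{proposition}

The proof occupies the rest of the section.

\subsection{The map}
Write $\psi_u=\sum_m c_{u,m}|\langle m,\cdot\rangle|$ as in~\eqref{eq:zonal}, using one set of vectors $m$ for all $u$. To the pairs $(u,m)$ assign distinct integers $n_{u,m}\ge2$. Choose a positive integer $L$ such that $Lu\in\Z^2$ and $Lc_{u,m}\in n_{u,m}\Z$ for all $u,m$, and set $K=L^2$. These choices do not involve the ground field.

Every prime field has irreducible polynomials of all degrees. Take one of degree $n_{u,m}$, and let $p_{u,m}$ be its power of degree $2Lc_{u,m}$. The polynomials $p_{u,m}$ are pairwise coprime and do not vanish at $0$. Let $y=(y_1,y_2)$ be coordinates on the torus $\bT=\mathbb G_m^2$, and write $y^m=y_1^{m_1}y_2^{m_2}$. Define
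\[
P_u=\prod_m y^{-Lc_{u,m}m}\,p_{u,m}(y^m),\qquad
f=(F_1,F_2)=\Big(\prod_{u\in U}P_u^{Lu_1},\ \prod_{u\in U}P_u^{Lu_2}\Big).
\]
The map $f$ is defined over the prime field. To compute its degrees we pass to an algebraically closed field $\bk$.

The zero set of $P_u$ in $\bT$ is a union of irreducible curves of the form $\{y^m=c\}$, which we call \emph{special}. Each special curve belongs to only one $u$.

Let $v$ be a discrete valuation, trivial on $\bk$, on the function field of $\bT$ or of a non-special irreducible curve in $\bT$. Put $\trop v=(v(y_1),v(y_2))$. If $w=\trop v$, then the $m$-th factor of $P_u$ has valuation at least $-Lc_{u,m}|\langle m,w\rangle|$. Equality holds unless $\langle m,w\rangle=0$ and the residue of $y^m$ is a root of $p_{u,m}$. In particular, by (ii),
\begin{equation}\label{eq:nocancel}
v(P_u)=-L\psi_u(w)\quad\text{and}\quad (v(F_1),v(F_2))=K\,T(w)\qquad\text{if }w\in\Omega.
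\end{equation}

\begin{lemma}\label{lem:finite}
The map $f$ contracts no non-special irreducible curve $C\subset\bT$. In particular, $f$ is dominant.
\end{lemma}

\begin{proof}
The functions $y_1,y_2$ are not both constant on $C$, so $\bk(C)$ has a place $v$ with $w=\trop v\ne0$. At most one $m$ is orthogonal to $w$. By coprimality, the equality $v(P_u)=-L\psi_u(w)$ can therefore fail for at most one $u$. Hence $(v(F_1),v(F_2))\in KT(w)+\R u$ for some $u\in U$. This vector is non-zero by (i), so $f$ is not constant on $C$.

It follows that, off the special curves, $f$ is a morphism to $\bT$ with finite fibers. So $f$ is dominant.
\end{proof}

\subsection{Degree sequence}
We regard $f$ as a selfmap of $\bP^1\times\bP^1$. Let $H$ be the sum of the two fiber classes, and put $\deg D=(D\cdot H)$. Every non-zero rational function $\phi$ satisfies the product formula $\sum_D\deg D\,\ord_D(\phi)=0$, where $D$ runs over the prime divisors. Set
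\[
v_{D,n}(\phi)=\ord_D(\phi\circ f^n),\qquad w_{D,n}=\trop v_{D,n}.
\]
The class $f^{n*}H$ is represented by the sum of the polar divisors of $y_1\circ f^n$ and $y_2\circ f^n$. So the product formula gives
\begin{equation}\label{eq:degree}
(f^{n*}H\cdot H)=\frac12\sum_D\deg D\,\|w_{D,n}\|_1 .
\end{equation}

\begin{lemma}\label{lem:dichotomy}
For all $D$ and $n$, either $w_{D,n}\in\Omega$, or $w_{D,n}=0$ and $v_{D,n}$ is a positive multiple of $\ord_C$ for an irreducible curve $C\subset\bT$. Moreover,
\[
w_{D,n+1}=
\begin{cases}
K\,T(w_{D,n})&\text{in the first case},\\
L\sum_u v_{D,n}(P_u)\,u&\text{in the second case},
\end{cases}
\]
and the last sum has at most one non-zero term, whose coefficient is positive.
\end{lemma}

\begin{proof}
The dichotomy holds for $n=0$, because the four boundary divisors give the vectors $\pm e_1,\pm e_2$. Assume that it holds for $n$. Since $v_{D,n+1}(\phi)=v_{D,n}(\phi\circ f)$, the formula for $w_{D,n+1}$ follows from~\eqref{eq:nocancel} and the definition of $f$. In the second case, $v_{D,n}(P_u)=0$ unless $C$ is a special curve belonging to $u$.

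In the first case, and in the second case with $C$ special, we get $w_{D,n+1}\in\Omega$ by (ii). If $C$ is not special, then Lemma~\ref{lem:finite} shows that $f$ sends the generic point of $C$ to the generic point of a curve $C'\subset\bT$. Then $v_{D,n+1}$ is a positive multiple of $\ord_{C'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tropical}]
Put $V(0)=0$, and consider the finite sums $\mathcal V_n=\sum_D\deg D\,V(w_{D,n})$. The product formula for $P_u\circ f^n$, combined with~\eqref{eq:nocancel}, gives
\[
\sum_{w_{D,n}=0}\deg D\;v_{D,n}(P_u)=L\sum_{w_{D,n}\ne0}\deg D\;\psi_u(w_{D,n}).
\]
Using Lemma~\ref{lem:dichotomy} and then~\eqref{eq:eigen}, we find
\[
\mathcal V_{n+1}=K\sum_{w_{D,n}\ne0}\deg D\,\Big(V(Tw_{D,n})+\sum_u\psi_u(w_{D,n})V(u)\Big)=K\mu\,\mathcal V_n .
\]
By (iii) and~\eqref{eq:degree}, the ratio of $\mathcal V_n$ to $(f^{n*}H\cdot H)$ lies between two positive constants. Hence $\lambda(f)=K\mu$. The same is true of $f$ viewed as a selfmap of $\bP^2$.
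\end{proof}

\section{Theta series from piecewise linear maps}

We now produce data as in Proposition~\ref{prop:tropical} for which~\eqref{eq:eigen} becomes a linear system with theta series as coefficients.

\subsection{Setup}\label{sec:setup}
Fix integers $r\ge1$ and $t\ge5$, and put
\begin{gather*}
x=t^2,\qquad X=x^2,\qquad W=\{\pm x,\ \pm1,\ \pm x^{-1},\ X^{-1}\},\\
\gamma=\frac1{100r},\qquad\delta=\gamma^3,\qquad\eta=\gamma^6,\qquad\epsilon=\gamma^{11}.
\end{gather*}
For $\omega\in W\cup\{X\}$ and $|z|<1$ define
\begin{equation}\label{eq:series}
\xi_\omega(z)=\sum_{k\ge0}\omega^kz^{k^2+4k+2},\qquad
\beta(z)=\frac{z+(X-1)z\,\xi_X(z)}{1-z}+2\eta\,\xi_X(z).
\end{equation}
We also write $\xi_*(z)=z$ and $W^*=W\cup\{*\}$. Note that $X\notin W$.

\begin{proposition}\label{prop:system}
There is an absolute constant $C_0$ with the following property. Let $M\ge C_0r^{12}X$ be real. For $1\le i,j\le r$ and $\omega\in W^*$, let $A_{ij}$ and $B^\omega_{ij}$ be rational numbers with
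\[
|A_{ij}-M|\le\epsilon M,\qquad |B^\omega_{ij}|\le\epsilon M.
\]
Suppose that $0<z<1/(4X)$ and that there are positive numbers $v_1,\dots,v_r$ such that
\begin{equation}\label{eq:system}
v_i=\sum_{j=1}^r\Big(A_{ij}\,\beta(z)+\sum_{\omega\in W^*}B^\omega_{ij}\,\xi_\omega(z)\Big)v_j\qquad\text{for all }i.
\end{equation}
Then $1/z$ is realizable.
\end{proposition}

\subsection{Clocks}
A \emph{track} is a triple $\tau=(i,\omega,c)$ with $1\le i\le r$, $\omega\in W$ and $c=\pm\frac18$. We call $i$ its \emph{type}, so there are $14$ tracks of each type.

To each track assign two rotations $g_\tau,g'_\tau\in SO_2(\Q)$. Since rational points are dense on the circle, we can arrange the following.
\begin{itemize}
\item The vectors $u_\tau:=g_\tau e_1$ lie in the closed first quadrant and include $e_1$ and $e_2$.
\item The vectors $g'_\tau e_1$ have arguments in $[2\pi/3,5\pi/6]$.
\item The $28r$ lines spanned by all these vectors make angles at least $\gamma$ with each other.
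\end{itemize}
Each of these rotations $g$ defines a \emph{chart}, in which $(a,b)$ stands for the vector $g(a,\delta b)$. For $\tau=(i,\omega,c)$ put
\[
\nu=(X/|\omega|)^{1/2}\in\{t,t^2,t^3,t^4\},\qquad s=a-|b|/4 .
\]
The track $\tau$ has four \emph{sectors}, on each of which we define a linear map $T$ and a linear form $\Psi$:
\[
\begin{array}{l|c|c|c|c}
\text{sector}&\text{chart}&\text{range}&T(a,b),\ \text{in the chart }g'_\tau&\Psi\\ \hline
\text{launch}&g_\tau&|b|\le a&\big((1+c)a,\ 4a\big)&a\\
\text{waiting}&g'_\tau&|b|\le5a/\nu&(a,\ \nu b)&a\\
\text{event (two)}&g'_\tau&3a\le\pm b\le5a&\big(X|b|/4+\omega s,\ 32\omega^2s/X\big)&a+\eta(|b|-2a)
\end{array}
\]

On every sector we have $a\le|w|\le2a$, where $w$ is the vector with coordinates $(a,b)$. On an event sector $|s|\le a/4$, so the image $(a',b')$ satisfies $Xa/2\le a'\le2Xa$ and $|b'|\le8a$. It follows that $T$ maps all four sectors into the part $\{|b|\le5a\}$ of the chart $g'_\tau$, and that $|Tw|\le4X|w|$ on them. In particular, $T$ sends their non-zero vectors into the open second quadrant.

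Extend $T$ to the negatives of the sectors by $T(-w)=T(w)$. The sectors and their negatives are separated by $O(r)$ gaps, whose angles lie between $\delta$ and $\pi/2$. Extend $T$ linearly across each gap. Then the components $T_1,T_2$ of $T$ are PL functions, and all their linear pieces have norm $O(X/\delta)$. Here and below, implied constants are absolute. Since the open second quadrant is convex, it contains $T(w)$ for every $w\ne0$. Thus condition (i) of Proposition~\ref{prop:tropical} holds for
\[
U=\{\pm u_\tau:\tau\text{ a track}\}.
\]

\begin{lemma}\label{lem:clock}
Let $\tau=(i,\omega,c)$, and put $n_k=k^2+4k+1$ for $k\ge0$. In the chart $g'_\tau$ we have
\[
T^{n_k}u_\tau=(X^k+c\omega^k,\ \pm4X^k).
\]
This point is interior to an event sector and has $s=c\omega^k$. For $n_k<n<n_{k+1}$, the point $T^nu_\tau$ is interior to the waiting sector and has $a=X^{k+1}+c\omega^{k+1}$.
\end{lemma}

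\begin{proof}
The formula holds for $k=0$. Assume that it holds for $k$. Since $|c\omega^k|\le X^k/8$, the ratio $|b|/a$ lies in $[32/9,32/7]\subset(3,5)$. So the next point of the orbit has
\[
a=X^{k+1}+c\omega^{k+1},\qquad |b|=4|\omega|^{k+2}/X=4X^{k+1}\nu^{-(2k+4)}.
\]
As long as $|b|\le4X^{k+1}/\nu$, we have $|b|/a\le32/(7\nu)<5/\nu$. The orbit therefore spends $2k+4$ steps inside the waiting sector, after which $|b|=4X^{k+1}$. This happens at time $n_k+2k+5=n_{k+1}$.
\end{proof}

\subsection{Convex functions}
For each type $j$ we define a function $\ell_j$ on the union of the sectors. On the sectors of the track $(i,\omega,c)$ it is given by
\[
\ell_j=\frac{A_{ij}}{28}\,\Psi+
\begin{cases}
B^*_{ij}\,a/28&\text{on the launch sector},\\
0&\text{on the waiting sector},\\
16c\,B^\omega_{ij}\,s&\text{on the event sectors}.
\end{cases}
\]
We extend $\ell_j$ evenly to the negatives of the sectors.

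\begin{lemma}\label{lem:output}
For all types $i,j$ and all $0<z<1/(4X)$,
\[
2\sum_{\tau\text{ of type }i}\ \sum_{n\ge0}z^{n+1}\ell_j(T^nu_\tau)=A_{ij}\,\beta(z)+\sum_{\omega\in W^*}B^\omega_{ij}\,\xi_\omega(z).
\]
\end{lemma}

\begin{proof}
Fix $\omega\in W$, and average over the two values of $c$. By Lemma~\ref{lem:clock}, the average of $a$ at time $n$ is $1$ for $n=0,1$, and it increases by $(X-1)X^k$ from time $n_k$ to time $n_k+1$. Otherwise it does not change. The average of $\Psi-a$ is $2\eta X^k$ at time $n_k$ and zero at all other times. Since $\xi_X=\sum_kX^kz^{n_k+1}$, the average of $\sum_nz^{n+1}\Psi(T^nu_\tau)$ is $\beta(z)$. As there are $14$ tracks of type $i$, this accounts for the term $A_{ij}\beta$.

Similarly, the launch sectors contribute $B^*_{ij}z$. The remaining contribution of the two tracks $(i,\omega,\pm\frac18)$ is $2\cdot2\cdot16c^2B^\omega_{ij}\xi_\omega=B^\omega_{ij}\xi_\omega$.
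\end{proof}

Next we extend the functions $\ell_j$ to convex functions. For a sector $S$, write $\Psi_S$ and $\ell_{j,S}$ for the linear forms on $\R^2$ that agree with $\Psi$ and $\ell_j$ on $S$. The linear forms $a$ and $b$ have norms $1$ and $1/\delta$. So the hypotheses on $A_{ij}$ and $B^\omega_{ij}$ give
\begin{equation}\label{eq:close}
\Big\|\ell_{j,S}-\frac M{28}\Psi_S\Big\|\le\frac{\epsilon M}\delta .
\end{equation}

\begin{lemma}\label{lem:convex}
For each sector $S$, let $l_S$ be a rational linear form with $\|l_S-\frac M{28}\Psi_S\|\le2\epsilon M/\delta$. Then the convex PL function $\max_S|l_S|$ agrees with $l_S$ on each $S$, and it is positive on $S\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $w\in S$ have coordinates $(a,b)$, and let $S'\ne S$ be another sector. We claim that
\begin{equation}\label{eq:margin}
\Psi_S(w)-|\Psi_{S'}(w)|\ge\eta a .
\end{equation}
Suppose first that $S'$ lies in another chart, in which $w$ has coordinates $(a',b')$. Then $|a'|\le(\cos\gamma+5\delta)a$ and $|b'|\le2a/\delta$. Therefore
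\[
|\Psi_{S'}(w)|\le|a'|+\eta|b'|\le(\cos\gamma+7\delta)a\le(1-\eta)a,
\]
whereas $\Psi_S(w)\ge a$.

Now suppose that $S$ and $S'$ lie in the same chart. If $S$ is the waiting sector, then $|b|\le a$, so $0\le\Psi_{S'}(w)\le(1-\eta)a$. If $S$ is an event sector, then $\Psi_S(w)\ge(1+\eta)a$ and $0\le\Psi_{S'}(w)\le a$. This proves~\eqref{eq:margin}.

Since $a\ge|w|/2$, we conclude that
\[
l_S(w)-|l_{S'}(w)|\ge\Big(\frac\eta{56}-\frac{4\epsilon}\delta\Big)M|w| .
\]
The right side is positive for $w\ne0$, because $\epsilon/\delta=\gamma^2\eta\le10^{-4}\eta$.
\end{proof}

\begin{corollary}\label{cor:psi}
If $C_0$ is large enough, there are convex PL functions $\psi_u$, $u\in U$, linear on each sector, such that $T=-\sum_u\psi_u\,u$ and
\[
\psi_{u_\tau}+\psi_{-u_\tau}=2\ell_j\quad\text{on the sectors, whenever $\tau$ has type $j$.}
\]
\end{corollary}

\begin{proof}
Let $\tau$ have type $j$. If $u_\tau\ne e_1,e_2$, put $\psi_{\pm u_\tau}=\max_S|\ell_{j,S}|$. By~\eqref{eq:close} and Lemma~\ref{lem:convex}, this function agrees with $\ell_j$ on the sectors.

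Now suppose $u_\tau=e_p$ with $p\in\{1,2\}$. Write $T_p=\sum c_m|\langle m,\cdot\rangle|$ as in~\eqref{eq:zonal}, and put $\varphi=\sum|c_m|\,|\langle m,\cdot\rangle|$. The functions $\varphi\mp T_p/2$ are convex. On each sector $S$, the function $\varphi$ is given by a linear form $\varphi_S$ of norm $O(rX/\delta)$. This norm is at most $\epsilon M/\delta$ if $C_0$ is large enough, so Lemma~\ref{lem:convex} applies to the forms $\ell_{j,S}-\varphi_S$. Put
\[
\psi_{\pm e_p}=\max_S|\ell_{j,S}-\varphi_S|+\varphi\mp T_p/2 .
\]
These two functions are convex, and their sum is $2\ell_j$ on the sectors. Finally, the terms with $u\ne\pm e_1,\pm e_2$ cancel in pairs, so $-\sum_u\psi_u\,u=T_1e_1+T_2e_2=T$.
\end{proof}

\subsection{Dynamical degree}

\begin{proof}[Proof of Proposition~\ref{prop:system}]
Let $\Omega$ be the union of the open rays through the points $\pm T^nu_\tau$, $n\ge0$. By Lemma~\ref{lem:clock}, it lies in the interior of the sectors and their negatives. So condition (ii) of Proposition~\ref{prop:tropical} holds for the functions in Corollary~\ref{cor:psi}. For $w\in\Omega$ define
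\[
V(w)=\sum_{n\ge0}z^{n+1}\sum_{j=1}^rv_j\,\ell_j(T^nw).
\]
By Lemma~\ref{lem:convex}, each $\ell_j(w)/|w|$ lies between two positive constants on $\Omega$. Since $|Tw|\le4X|w|$ and $4Xz<1$, the series converges and the same is true of $V(w)/|w|$. The function $V$ is even and positively homogeneous.

Lemma~\ref{lem:output} and~\eqref{eq:system} give $2\sum_{\tau\text{ of type }i}V(u_\tau)=v_i$ for every $i$. Hence, by Corollary~\ref{cor:psi},
\[
\sum_{u\in U}\psi_u(w)V(u)=\sum_jv_j\,\ell_j(w)=z^{-1}V(w)-V(Tw).
\]
This is~\eqref{eq:eigen} with $\mu=1/z$, so Proposition~\ref{prop:tropical} applies.
\end{proof}

\section{Proof of algebraic independence}

It remains to find a system of the form~\eqref{eq:system} that is satisfied at $z=e^{-2\pi\sqrt N}$. From here on the argument involves only theta functions, linear algebra and number theory.

\subsection{Setup}
For $\omega\ne0$ and $|z|<1$ put
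\[
\vartheta(\omega)=\sum_{k\in\Z}\omega^kz^{k^2},\qquad
G(z)=\frac{\vartheta(1)-\vartheta(-1)}{2\,(\vartheta(1)+\vartheta(-1))}=\frac{z+z^9+\cdots}{1+2z^4+\cdots}.
\]
In Jacobi's notation with nome $z$, we have $\vartheta(e^{2\imunit u})=\theta_3(u)$ and $\vartheta(-e^{2\imunit u})=\theta_4(u)$. Write $\theta_i=\theta_i(0)$. We use the classical identities
\[
\theta_3^3\,\theta_3(2u)=\theta_3(u)^4+\theta_1(u)^4,\qquad
\theta_2^2\,\theta_1(u)^2=\theta_3^2\,\theta_4(u)^2-\theta_4^2\,\theta_3(u)^2,\qquad
\theta_2^4=\theta_3^4-\theta_4^4;
\]
see~\cite[Chapter XXI]{WW} and~\cite[\S20.7]{DLMF}. Eliminating $\theta_1(u)$ and $\theta_2$, and recalling that $X=x^2$, we obtain
\begin{equation}\label{eq:dup}
\vartheta(1)^3\,\vartheta(X)=\vartheta(x)^4+\frac{\big(\vartheta(1)^2\vartheta(-x)^2-\vartheta(-1)^2\vartheta(x)^2\big)^2}{\vartheta(1)^4-\vartheta(-1)^4}.
\end{equation}
Write $\vartheta(\omega)=1+z\,\sigma(\omega)$. For $\omega\in\{\pm1,\pm x,X\}$, comparison with~\eqref{eq:series} gives
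\begin{equation}\label{eq:sigma}
\sigma(\omega)=\omega+\omega^{-1}+z\,(\omega^2\xi_\omega+\omega^{-2}\xi_{1/\omega}).
\end{equation}

\subsection{Removing the dominant series}
Let $\xi=(\xi_\omega)_{\omega\in W^*}$. This is an $8$-tuple that includes $\xi_*=z$ but not $\xi_X$. The key point in the next lemma is that the linear coefficients of $\Pi$ are small.

\begin{lemma}\label{lem:remove}
There is an absolute constant $d_0\ge1$ with the following property. For all $r$ and $t$ there are polynomials $\Pi,\Delta$ in eight variables, with rational coefficients and degree at most $d_0$, such that
\[
\Delta(\xi(z))\,\big(\beta(z)-G(z)\big)=\Pi(\xi(z)),\qquad\Delta(0)=1,\qquad\Pi(0)=0 .
\]
All their coefficients are $O(x^{d_0})$, and the linear coefficients of $\Pi$ are $O(1/x)$.
\end{lemma}

\begin{proof}
Treat $x$, $\eta$ and the eight components of $\xi$ as indeterminates. Let $\cR$ be the ring of quotients of polynomials in $\xi$ with coefficients in $\Q[x^{\pm1},\eta]$ whose denominator equals $1$ at $\xi=0$. It suffices to represent $\beta-G$ by one fixed element of $\cR$ that vanishes at $\xi=0$ and has linear coefficients $O(1/x)$, uniformly for $0<\eta\le1$. Indeed, such a quotient has the same linear part as its numerator.

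Let $(\sigma_1,\sigma_2,\sigma_3,\sigma_4)=(\sigma(x),\sigma(-x),\sigma(1),\sigma(-1))$. The expression that is squared in~\eqref{eq:dup} is a polynomial in $z$ and the $\sigma_i$ divisible by $z$. So~\eqref{eq:dup} can be rewritten as
\[
\sigma(X)=R(z,\sigma_1,\dots,\sigma_4),
\]
where $R$ is a fixed rational function. It is the quotient of a polynomial by the polynomial
\[
(1+z\sigma_3)^3\,\frac{(1+z\sigma_3)^4-(1+z\sigma_4)^4}{16z},
\]
and it satisfies
\begin{equation}\label{eq:R0}
R(0,\sigma_1,\dots,\sigma_4)=4\sigma_1-3\sigma_3+\frac{(\sigma_3-\sigma_4+\sigma_2-\sigma_1)^2}{\sigma_3-\sigma_4}.
\end{equation}

Now substitute~\eqref{eq:sigma} for the $\sigma_i$. Modulo $z$ we have $\sigma_1=-\sigma_2=x+x^{-1}$ and $\sigma_3=-\sigma_4=2$. So the denominator of $R$ is $1$ modulo $z$, and $R$ is $X+X^{-1}$ modulo $z$. Hence
\[
\rho:=X^{-2}\,\frac{R-X-X^{-1}}z-X^{-4}\xi_{1/X}
\]
belongs to $\cR$. By~\eqref{eq:sigma} for $\omega=X$, we have $\xi_X(z)=\rho(\xi(z))$.

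We next bound the linear part of $\rho$. The series $\xi_\omega(z)$ with $\omega\in W\cup\{X\}$ are all divisible by $z^2$. Therefore $\rho$ has zero constant term, and the coefficient of $z$ in its linear part is also zero. At the point $(\sigma_i)$ above, the partial derivatives of~\eqref{eq:R0} are $O(x)$ with respect to $\sigma_1,\sigma_2$ and $O(x^2)$ with respect to $\sigma_3,\sigma_4$. By~\eqref{eq:sigma} and the chain rule, the coefficient of each $\xi_\omega$, $\omega\in W$, in the linear part of $(R-X-X^{-1})/z$ is $O(x^3)$. Since $X^2=x^4$, all linear coefficients of $\rho$ are $O(1/x)$.

Finally,
\[
\beta=\frac{z+(X-1)z\rho}{1-z}+2\eta\rho,\qquad
G=z\,\frac{1+z(\xi_1-\xi_{-1})/2}{1+z^2(\xi_1+\xi_{-1})} .
\]
Both lie in $\cR$ and vanish at $\xi=0$. The linear part of their difference is $2\eta$ times that of $\rho$.
\end{proof}

\subsection{Singular moduli}
From now on $N$ is a large integer, and
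\[
z=e^{-2\pi\sqrt N},\qquad\kappa=1/G(z).
\]
Thus $(\star)$ holds, and $\kappa z\to1$ as $N\to\infty$.

\begin{lemma}\label{lem:cm}
The number $\kappa$ is algebraic of degree $h=O(N)$, and its other conjugates are $O(\kappa^{1/2})$.
\end{lemma}

\begin{proof}
The square of the elliptic modulus for the nome $z$ is
\[
m=1-\frac{\vartheta(-1)^4}{\vartheta(1)^4}=1-\Big(\frac{\kappa-2}{\kappa+2}\Big)^4 .
\]
The usual formula for the modular invariant $j$ in terms of the modulus, combined with Landen's transformation, gives
\[
j(\imunit\sqrt N)=\frac{16\,(1+14m+m^2)^3}{m(1-m)^4}=J(\kappa).
\]
Here $J\in\Q(Y)$ is a fixed rational function with $J(Y)=Y+O(1)$ at infinity. Choose $C$ such that $J$ is injective and satisfies $|J(Y)|\ge|Y|/2$ on the set $\{|Y|>C\}$.

The number $j(\imunit\sqrt N)$ is algebraic. Its conjugates are the values $j\big((-b+2\imunit\sqrt N)/2a\big)$, where $(a,b,c)$ runs over the reduced primitive positive binary quadratic forms of discriminant $-4N$; see~\cite[\S\S11,13]{Cox}. These forms satisfy $|b|\le a\le\sqrt{4N/3}$, so there are $O(N)$ of them. Hence $\kappa$ is algebraic of degree $O(N)$.

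Only the form $(1,0,N)$ has $a=1$. Since $j(\tau)-e^{-2\pi\imunit\tau}$ is bounded for $\operatorname{Im}\tau\ge\sqrt3/2$, the other conjugates of $j(\imunit\sqrt N)$ are $O(e^{\pi\sqrt N})$. Now let $\kappa'\ne\kappa$ be a conjugate of $\kappa$ with $|\kappa'|>C$. Then $J(\kappa')$ is a conjugate of $J(\kappa)$, and it is different from $J(\kappa)$ by injectivity. So $|\kappa'|\le2|J(\kappa')|=O(\kappa^{1/2})$.
\end{proof}

Lind~\cite{Lin84} realized Perron numbers as eigenvalues of non-negative integer matrices. We need a quantitative statement of the same kind. It is much easier, because rational entries are allowed.

\begin{corollary}\label{cor:matrix}
There is a rational $h\times h$ matrix $E$, with all entries equal to $\kappa/h+O(\kappa^{1/2})$, that has a positive eigenvector $(\zeta_1,\dots,\zeta_h)$ with eigenvalue $\kappa$.
\end{corollary}

\begin{proof}
Let $E_0$ be the companion matrix of the minimal polynomial of $\kappa$. Over $\R$ it is conjugate to a block diagonal matrix whose first block is $(\kappa)$. The other blocks are real conjugates of $\kappa$, or multiples of plane rotations corresponding to pairs of complex conjugates. By Lemma~\ref{lem:cm}, they have norm $O(\kappa^{1/2})$.

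Conjugate further by an orthogonal matrix that takes the first basis vector to $h^{-1/2}(1,\dots,1)$. The result has entries $\kappa/h+O(\kappa^{1/2})$, and $(1,\dots,1)$ is an eigenvector for $\kappa$. Now approximate the total conjugating matrix by an element of $GL_h(\Q)$.
\end{proof}

\subsection{The linear system}

\begin{proposition}\label{prop:realizable}
For all sufficiently large $N$, the number $e^{2\pi\sqrt N}$ is realizable.
\end{proposition}

\begin{proof}
Let $\cA$ be the set of multi-indices $\alpha\in\Z_{\ge0}^8$ with $1\le|\alpha|\le d_0$. The number $n=2\,\#\cA$ is an absolute constant. In \S\ref{sec:setup} we take
\[
r=hn,\qquad t=N^6,
\]
and we put $\Lambda=x^{d_0+1}$. Then $r=O(N)$, $x=N^{12}$ and $1/\epsilon=O(N^{11})$. All of these parameters are bounded by fixed powers of $N$, whereas $\kappa$ and $1/z$ grow faster than any power.

Let $\Pi=\sum\Pi_\alpha\xi^\alpha$ and $\Delta=1+\sum\Delta_\alpha\xi^\alpha$ be as in Lemma~\ref{lem:remove}, with sums over $\cA$. From now on $\xi$, $\beta$, $\Pi$ and $\Delta$ denote the real numbers obtained by evaluating at $z$. Since $\kappa G(z)=1$, the lemma gives
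\begin{equation}\label{eq:main}
\Delta=\kappa\beta\Delta-\kappa\Pi .
\end{equation}

We first turn~\eqref{eq:main} into a linear system. Put $q_\alpha=\Lambda^{|\alpha|}\xi^\alpha$, so that $q_0=1$. Let $p_1,\dots,p_n$ be the numbers $\Delta\pm q_\alpha$, $\alpha\in\cA$. Every component of $\xi$ is $O(z)$. So the $p_i$ tend to $1$ as $N\to\infty$, and in particular they are positive.

The average of the $p_i$ is $\Delta$, and each $q_\alpha$ with $\alpha\in\cA$ is half the difference of two of them. Moreover,
\[
q_0=\Delta-\sum_{\alpha\in\cA}\Delta_\alpha\Lambda^{-|\alpha|}q_\alpha .
\]
Thus every $q_\alpha$ with $0\le|\alpha|\le d_0$ is a linear combination of the $p_i$ with rational coefficients of size $O(1)$.

For each $\alpha\in\cA$ choose a factorization $\xi^\alpha=\xi_{\omega(\alpha)}\,\xi^{\alpha'}$ with $\omega(\alpha)\in W^*$ and $|\alpha'|=|\alpha|-1$. Then
\[
q_\alpha=\Lambda\,\xi_{\omega(\alpha)}\,q_{\alpha'},\qquad
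\Pi=\sum_{\alpha\in\cA}\Pi_\alpha\Lambda^{1-|\alpha|}\,\xi_{\omega(\alpha)}\,q_{\alpha'} .
\]
The coefficients $\Pi_\alpha\Lambda^{1-|\alpha|}$ are $O(1/x)$. For $|\alpha|=1$ this is the last assertion of Lemma~\ref{lem:remove}, and for $|\alpha|\ge2$ it follows from the choice of $\Lambda$. Combining these formulas with~\eqref{eq:main}, we obtain
\begin{equation}\label{eq:p}
p_i=\sum_{j=1}^n\Big(\frac\kappa n\,\beta+\sum_{\omega\in W^*}\big(\kappa\,b^\omega_{ij}+c^\omega_{ij}\big)\xi_\omega\Big)p_j,
\end{equation}
with rational numbers $b^\omega_{ij}=O(1/x)$ and $c^\omega_{ij}=O(\Lambda)$.

It remains to eliminate the irrational coefficient $\kappa$. Take $E$ and $\zeta$ from Corollary~\ref{cor:matrix}. Index the $r$ types by pairs $(k,i)$ with $1\le k\le h$ and $1\le i\le n$, and put $v_{(k,i)}=\zeta_kp_i>0$. Multiply~\eqref{eq:p} by $\zeta_k$ and use $\kappa\zeta_k=\sum_lE_{kl}\zeta_l$. The result is~\eqref{eq:system}, with the rational coefficients
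\[
A_{(k,i),(l,j)}=\frac{E_{kl}}n,\qquad
B^\omega_{(k,i),(l,j)}=E_{kl}\,b^\omega_{ij}+I_{kl}\,c^\omega_{ij},
\]
where $I$ is the identity matrix.

Set $M=\kappa/r$. Every $A$-coefficient is $M+O(\kappa^{1/2})$, and every $B$-coefficient is $O(M/x+\Lambda)$. Each of $\kappa^{1/2}$, $M/x$ and $\Lambda$ is $o(\epsilon M)$ as $N\to\infty$. We also have $M\ge C_0r^{12}X$ and $4Xz<1$ for large $N$. So Proposition~\ref{prop:system} shows that $1/z$ is realizable.
\end{proof}

\subsection{A theorem of Philippon and Diaz}
We need the following special case of a result of Philippon~\cite{Phi86}, later sharpened by Diaz~\cite{Dia89}. See~\cite[Chapter 14, \S2]{NP01}, where a better bound is given under a weaker hypothesis.

\begin{theorem}\label{thm:PD}
Let $(a_1,\dots,a_m)$ and $(b_1,\dots,b_m)$ be tuples of complex numbers. Suppose that there is a constant $C$ such that
\[
\Big|\sum_ik_ia_i\Big|\ge(1+|k|)^{-C}\quad\text{and}\quad\Big|\sum_ik_ib_i\Big|\ge(1+|k|)^{-C}
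\]
for all non-zero $k\in\Z^m$. Then the $m^2$ numbers $e^{a_ib_j}$ generate a field of transcendence degree at least $m/2-1$ over $\Q$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Proposition~\ref{prop:realizable} provides the integers $K_N$ and the maps $f_N$. Each number $e^{2\pi\sqrt N}=(-1)^{-2\imunit\sqrt N}$ is transcendental by the Gelfond--Schneider theorem.

Let $P$ be a product of $n$ distinct primes. The $2^n$ algebraic integers $\sqrt D$, with $D\mid P$, are linearly independent over $\Q$. A non-zero integer combination of them, with coefficient vector $k$, has norm at least $1$ in absolute value. All its conjugates are bounded by a constant times $|k|$. So the tuples $(\sqrt D)_{D\mid P}$ and $(\pi\sqrt D)_{D\mid P}$ satisfy the hypothesis of Theorem~\ref{thm:PD}.

Each product $\sqrt D\cdot\pi\sqrt{D'}$ is an integer multiple of $\pi\sqrt{D''}$ for some $D''\mid P$. Hence the numbers $e^{\pi\sqrt D}$, $D\mid P$, generate a field of transcendence degree at least $2^{n-1}-1$.

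For each $D$ and each large integer $l$ we have $\lambda(f_{l^2D})=K_{l^2D}\,(e^{\pi\sqrt D})^{2l}$. So $e^{\pi\sqrt D}$ is algebraic over the field generated by all the $\lambda(f_N)$. As $n$ is arbitrary, that field has infinite transcendence degree. A transcendence basis chosen among the $\lambda(f_N)$ is the required subfamily.
\end{proof}

\subsection{Higher dimensions}
A dominant rational selfmap of a $d$-dimensional projective variety has dynamical degrees $\lambda_0=1,\lambda_1,\dots,\lambda_d$. In every characteristic they are birational invariants and form a log-concave sequence, and $\lambda_d$ is an integer; see~\cite{Dan20,Tru20}.

\begin{corollary}\label{cor:products}
For every field $\bk$ and every $d\ge2$, there is a dominant rational selfmap of $\bP^d_\bk$ whose dynamical degrees generate a field of transcendence degree $\lfloor d/2\rfloor$.
\end{corollary}

\begin{proof}
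Choose $\lfloor d/2\rfloor$ selfmaps of $\bP^2$ with algebraically independent dynamical degrees, and add the identity of $\bP^1$ if $d$ is odd. Call these maps $g_i$. Their product $g$ is birationally conjugate to a selfmap of $\bP^d$.

Expanding intersection numbers on the product shows that $\lambda_p(g)$ is the maximum of $\prod_i\lambda_{p_i}(g_i)$ over all decompositions $p=\sum p_i$. By log-concavity, the ratios $\lambda_p(g)/\lambda_{p-1}(g)$ are the corresponding ratios for all the factors, listed in decreasing order. So the $\lambda_p(g)$ generate the same field as the $\lambda_1(g_i)$.
\end{proof}

\end{document}
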